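\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\Tmin}{T_{\rm min}}

\title{Contact forms with given short orbits and arbitrary volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every co-oriented contact structure on a closed manifold is known to admit contact forms of arbitrarily large systolic ratio. We show that such forms are obtained by changing \emph{any} contact form on a set of arbitrarily small volume. More generally, given contact forms $\alpha$ and $\beta$ and a number $T>0$, we find a form between them whose closed Reeb orbits of period at most $T$ are exactly those of $\alpha$, and which equals $\beta$ away from these orbits and a set of arbitrarily small volume. It follows that the supremum of the systolic ratio over all $\Lambda$-pinched forms on $S^{2n+1}$ is exactly $\Lambda^{n+1}$, and that no finite part of the period spectrum of a non-degenerate form restricts the volume. The proof uses a plug that fits into any flow box, and needs no open books. We also construct forms on $S^3$ with systolic ratio at least $N$ whose normalized mean rotation numbers exceed $-2N\log_2N$. This answers a question of Abbondandolo, Bramham, Hryniewicz and Salom\~ao in the negative.
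\end{abstract}

\maketitle

\section{Introduction}

Systolic geometry asks whether a space of small volume must contain a short closed geodesic. For Riemannian metrics the answer is often positive. Loewner and Pu found sharp inequalities for the two-torus and the projective plane, Gromov treated all essential manifolds \cite{Gro83}, and Croke treated the two-sphere \cite{Cro88}. Geodesic flows are Reeb flows, and \'Alvarez Paiva and Balacheff \cite{APB14} proposed to study the question for all contact forms.

Throughout, $(V,\xi)$ is a closed co-oriented contact manifold of dimension $2n+1\geq3$. A \emph{contact form} is a smooth $1$-form $\alpha$ with kernel $\xi$ that is positive with respect to the co-orientation. We write $R_\alpha$ for its Reeb vector field and $\Tmin(\alpha)\in(0,\infty]$ for the least period of a closed Reeb orbit. We write $\vol_\alpha$ for the measure defined by $\alpha\wedge(d\alpha)^n$, and $\vol(\alpha)$ for its total mass. The \emph{systolic ratio} is
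$$\rho(\alpha)=\frac{\Tmin(\alpha)^{n+1}}{\vol(\alpha)}.$$
The quotient of two contact forms is a positive function, so contact forms can be compared pointwise. We say that $\alpha'$ lies \emph{between} $\alpha$ and $\beta$ if $\min(\alpha,\beta)\leq\alpha'\leq\max(\alpha,\beta)$ at every point.

The ratio $\rho$ is bounded on convex hypersurfaces of $\R^{2n+2}$ \cite{AMO08}, and Zoll forms maximize it locally in the $C^2$-topology \cite{AB23,ABE23}. Globally there is no bound. Abbondandolo, Bramham, Hryniewicz and Salom\~ao proved this for the tight three-sphere \cite{ABHS18a} and then for all contact three-manifolds \cite{ABHS19}. Sa\u glam proved it in every dimension \cite{Sag18}, and later gave a second proof, which also controls the return time to a global section \cite{Sag20}. Recently Geiges, Hedicke and Sa\u glam showed that $\rho$ is unbounded on Bott-integrable forms in dimension three \cite{GHS26}. Each of these proofs works with a special contact form, adapted to the Hopf fibration, to an open book or to an integral of motion. Near a Zoll form, it is known that $\rho$ can be increased by $C^1$-small perturbations \cite{ABE23}. We also recall Hermann's earlier star-shaped domains of small volume and large displacement energy \cite{Her98}.

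The aim of this paper is to show that no special form is needed, and that the phenomenon concerns all short orbits and not only the shortest one. Our main result is Theorem \ref{main}. \emph{Given any two contact forms $\alpha$ and $\beta$ and any $T>0$, there is a contact form between them which has the same closed orbits of period at most $T$ as $\alpha$, and which equals $\beta$ outside the union of these orbits and a set of arbitrarily small volume.} We draw three consequences.

First, any contact form $\beta$ can be changed on a set of arbitrarily small volume so that the total volume hardly changes and all closed orbits below a given period disappear. Quantitatively, for every $\Lambda\geq1$,
\begin{equation}\label{growth}
\sup\{\rho(\alpha):\ \beta\leq\alpha\leq\Lambda\beta\}\ \geq\ \Lambda^{n+1}\rho(\beta),
\end{equation}
see Theorem \ref{pinched}. Letting $\Lambda\to\infty$ recovers the main theorems of \cite{ABHS19} and \cite{Sag18}, which our proof does not use. Second, (\ref{growth}) is optimal: on the standard sphere it is an equality for every convex $\beta$ and every $\Lambda$, see Theorem \ref{spheres}. Third, the volume of a non-degenerate form can be moved to any positive value without changing the closed orbits up to a given period, see Theorem \ref{anyvolume}.

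We keep one idea from \cite{ABHS18a,Sag18}, namely to remove volume by radial hamiltonians on many small balls. In those papers the plug is a mapping torus, so it can only be inserted where the Reeb flow is periodic. Our plug lives in an arbitrary flow box. It changes the speed of the flow by a bounded factor, while it displaces the trajectories as little as we wish. A short closed orbit of the new flow therefore stays close to a closed orbit of the old flow of bounded period, and generically the plugs can be placed away from all of those. One round of plugs turns $\alpha$ into $\beta$ on a definite fraction of the volume, and we repeat. Both the statement and this exhaustion are in the spirit of Alberti's Lusin-type theorem for gradients \cite{Alb91}.

The natural next question is whether $\rho$ is bounded on dynamically convex forms, that is, when all closed orbits have large Conley--Zehnder index. On $S^3$ this was asked in \cite{ABHS18b}, and it is listed as open in \cite{HLOQS26}. We do not settle it, but we obtain two partial results. Theorem \ref{anyvolume} shows that an index condition on the orbits up to a fixed multiple of $\Tmin$ gives no bound. The second result concerns all orbits. In \cite{ABHS18b}, forms on $S^3$ with $\rho$ close to $N$ were constructed whose normalized mean rotation numbers have infimum close to $2-(N-1)^2$, and Question (iii) there asks whether $\rho\geq N$ forces this much negative rotation. Theorem \ref{rotation} shows that it does not: the order $N\log N$ suffices.

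\section{Contact hamiltonians on flow boxes}

Given a contact form $\alpha$ and a smooth function $k$, let $X^\alpha_k$ be the vector field defined by
$$\alpha(X_k^\alpha)=k,\qquad \imath_{X_k^\alpha}d\alpha=dk(R_\alpha)\,\alpha-dk.$$
It is the unique contact vector field on which $\alpha$ takes the value $k$, and it depends linearly on the $1$-jet of $k$. For a positive function $h$ we have $X^\alpha_k=X^{\alpha/h}_{k/h}$. In particular $X^\alpha_h$ is the Reeb vector field of $\alpha/h$.

On $\R^{2n}$, with coordinates $z=(x_1,y_1,\dots,x_n,y_n)$, we put
$$\omega=\sum_i dx_i\wedge dy_i,\qquad Z=\frac12\sum_i(x_i\partial_{x_i}+y_i\partial_{y_i}),\qquad\lambda=\imath_Z\omega.$$
For $\alpha=dt+\lambda$ on $\R\times\R^{2n}$ one finds
\begin{equation}\label{field}
X_k^\alpha=(k-Zk)\,\partial_t+Y,\qquad \imath_Y\omega=(\partial_tk)\,\lambda-d_zk,
\end{equation}
where $Y$ is tangent to $\R^{2n}$. Indeed, the second equation is the condition on $\imath_{X_k^\alpha}d\alpha$, and evaluating it on $Z$ gives $\lambda(Y)=Zk$. For every $c\in\R^{2n}$, the coordinates
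\begin{equation}\label{centre}
t'=t+\tfrac12\,\omega(c,z-c),\qquad z'=z-c
\end{equation}
bring $dt+\lambda$ to the same form $dt'+\lambda$. So (\ref{field}) holds in these coordinates too.

By Darboux's theorem \cite[Theorem 2.5.1]{Gei08}, every contact form is locally equal to $dt+\lambda$. A \emph{flow box} for $\alpha$ is a compact set $Q\subset V$ with such coordinates on a neighbourhood, in which $Q=[0,L]\times C$ for some $L>0$ and some closed cube $C\subset\R^{2n}$. Any open subset of $V$ can be filled, up to an arbitrarily small volume, by finitely many pairwise disjoint flow boxes. To see this, divide it, up to a null set, into finitely many disjoint open sets each lying in a Darboux chart, and fill each of them by small cubes.

For $T>0$, let $P_T(\alpha)\subset V$ be the union of the closed Reeb orbits of $\alpha$ of period at most $T$.

\begin{lem}\label{stable}
The set $P_T(\alpha)$ is compact. If a compact set is disjoint from $P_T(\alpha)$, then it is disjoint from $P_T(\alpha/h)$ for all $h$ sufficiently $C^1$-close to $1$.
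\end{lem}

\begin{proof}
Suppose that $h_j\to1$ in $C^1$, that $q_j\in P_T(\alpha/h_j)$ and that $q_j\to q$. Some multiple $T_j$ of the period of $q_j$ lies in $[T/2,T]$, and we may assume that $T_j$ converges. The Reeb vector fields $X^\alpha_{h_j}$ converge uniformly to $R_\alpha$, so their flows converge uniformly on bounded time intervals. Hence $q\in P_T(\alpha)$. Both claims follow.
\end{proof}

\section{The plug}

In the next statement it is essential that neither the fraction $\kappa$ nor the lower bound on the crossing time depends on $\delta$.

\begin{lem}\label{plug}
For every $\Lambda\geq1$ there is $\kappa=\kappa(n,\Lambda)\in(0,1)$ with the following property. Let $Q=[0,L]\times C$ be a flow box for $\alpha$, let $\beta$ be a contact form with $\Lambda^{-1}\alpha\leq\beta\leq\Lambda\alpha$, and let $\delta>0$. Then there is a smooth path of contact forms $(\alpha_s)_{s\in[0,1]}$ with $\alpha_0=\alpha$ such that the following hold.
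\begin{enumerate}[label=(p\arabic*)]
\item\label{p1} Each $\alpha_s$ lies between $\alpha$ and $\beta$, and equals $\alpha$ outside a fixed compact subset of the interior of $Q$.
\item\label{p2} $\alpha_1=\beta$ on a subset of $Q$ of $\alpha$-volume at least $\kappa\vol_\alpha(Q)$.
\item\label{p3} Every point of $Q$ lies on a segment of a Reeb trajectory of $\alpha_s$ which runs inside $Q$ from a point $(0,z_-)$ to a point $(L,z_+)$. This segment takes time at least $L/(4\Lambda)$, and $|z_+-z_-|\leq\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\beta=\alpha/g$, so that $\Lambda^{-1}\leq g\leq\Lambda$. We need a cut-off function that varies slowly on a logarithmic scale. Let $\theta_0:\R\to[0,1]$ be smooth, with $\theta_0=1$ on $(-\infty,-1]$, $\theta_0=0$ on $[0,\infty)$ and $|\theta_0'|\leq2$. Put
$$\theta(u)=\theta_0\Big(\frac{\log 2u}{8\Lambda^2}\Big),\qquad u_0=\tfrac12e^{-8\Lambda^2}.$$
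Then $\theta$ extends smoothly to $[0,\infty)$, equals $1$ on $[0,u_0]$, vanishes on $[1/2,\infty)$, and satisfies
\begin{equation}\label{slow}
|u\,\theta'(u)|\leq\frac1{4\Lambda^2}.
\end{equation}
We also fix a smooth $b:\R\to[0,1]$ that is supported in $[L/4,3L/4]$ and equals $1$ on $[L/3,2L/3]$.

Subdivide $C$ into congruent cubes of side $2r\leq\delta$. To the cube with centre $c$ we associate the \emph{column}
$$Q_c=[0,L]\times\{|z-c|\leq r\},$$
on which we use the coordinates $(t',z')$ of (\ref{centre}). Since $c$ ranges over a bounded set, for small $r$ we have $|t'-t|\leq L/8$ on every column. Define
$$\chi=b(t')\,\theta\big(|z'|^2/r^2\big)\quad\text{on each }Q_c,$$
and $\chi=0$ outside the columns. Then $\chi$ is smooth and is supported in the union of the interiors of the columns. We set
$$h_s=1+s\chi\,(g-1),\qquad\alpha_s=\alpha/h_s.$$
The function $h_s$ lies between $1$ and $g$, which gives \ref{p1}. We have $\alpha_1=\beta$ wherever $t'\in[L/3,2L/3]$ and $|z'|^2\leq u_0r^2$. In both systems of coordinates $\vol_\alpha$ is the same multiple of the Lebesgue measure. So \ref{p2} holds with
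$$\kappa=\frac13\cdot\frac{\pi^nu_0^n}{4^n\,n!}.$$

Outside the support of $\chi$ the Reeb vector field of $\alpha_s$ is $\partial_t$. Hence it is enough to prove \ref{p3} for the points of a column $Q_c$, and a trajectory can enter $Q_c$ only through the bottom and leave it only through the top. Let $Z'$ be the radial vector field of the coordinates $(t',z')$. It has length $O(r)$, uniformly in $c$. Thus $|Z'g|\leq1/(4\Lambda)$ on all columns if $r$ is small. With $u=|z'|^2/r^2$ we have $Z'\chi=b(t')\,u\theta'(u)$. Using (\ref{slow}) and $|g-1|\leq\Lambda$, we get
$$|Z'h_s|\leq|g-1|\,|Z'\chi|+|Z'g|\leq\frac1{2\Lambda}.$$
Since $\Lambda^{-1}\leq h_s\leq\Lambda$, formula (\ref{field}) yields
$$\frac1{2\Lambda}\ \leq\ dt'(R_{\alpha_s})=h_s-Z'h_s\ \leq\ 2\Lambda\qquad\text{on }Q_c.$$
By the lower bound, every trajectory in $Q_c$ comes from the bottom and reaches the top. On the way $t'$ increases by at least $3L/4$, so by the upper bound the crossing takes time at least $L/(4\Lambda)$. Finally $|z_+-z_-|\leq2r\leq\delta$.
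\end{proof}

\section{Contact forms with the same short orbits}

\subsection{Making the closed orbits negligible}
The plugs have to avoid some closed orbits of period larger than $T$, and these may fill a set of positive volume. The next lemma removes this difficulty. It is a weak version of the generic non-degeneracy of Reeb orbits, compare \cite[Appendix A]{CGM20}. We include a proof because our perturbation must be local and must have a prescribed sign.

\begin{lem}\label{generic}
Let $\alpha$ and $\beta$ be contact forms and let $T>0$. Let $\Omega\subset V$ be an open set such that $\alpha\neq\beta$ at each point of $\Omega$ and $\overline\Omega\cap P_T(\alpha)=\emptyset$. Then there is a smooth path of contact forms $(\alpha_s)_{s\in[0,1]}$ with $\alpha_0=\alpha$ such that the following hold.
\begin{enumerate}[label=(g\arabic*)]
\item\label{g1} Each $\alpha_s$ lies between $\alpha$ and $\beta$, and equals $\alpha$ outside $\Omega$.
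\item\label{g2} $\overline\Omega\cap P_T(\alpha_s)=\emptyset$ for all $s$.
\item\label{g3} The points of $\Omega$ that lie on closed Reeb orbits of $\alpha_1$ form a null set.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\beta=\alpha/g$. Choose functions $u_i\in C_c^\infty(\Omega)$, $i\in\N$, with values in $[0,1]$, whose linear span is $C^1$-dense in $C^\infty_c(\Omega)$. Since $g-1$ has no zeros in $\Omega$, the span of the functions $k_i=(g-1)u_i$ is $C^1$-dense as well. For $p$ in the cube $\mathcal P=[0,1]^\N$, equipped with the product topology and the product measure, put
$$h_p=1+\sum_ip_i\epsilon_ik_i.$$
We take the numbers $\epsilon_i>0$ so small that $\sum\epsilon_i\leq1$, that the series converges in $C^\infty$ uniformly in $p$, and that Lemma \ref{stable} gives $\overline\Omega\cap P_T(\alpha/h_p)=\emptyset$ for all $p$. For every $p$, the path $\alpha_s=\alpha/h_{sp}$ then satisfies \ref{g1} and \ref{g2}. We show that it satisfies \ref{g3} for almost every $p$.

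Let $R_p=X^\alpha_{h_p}$ be the Reeb vector field of $\alpha/h_p$ and let $\phi^t_p$ be its flow. Let $E_i$ be the set of all $(p,q)\in\mathcal P\times\Omega$ for which some $\tau>0$ satisfies
\begin{equation}\label{moved}
\phi_p^\tau(q)=q,\qquad\frac{\partial}{\partial p_i}\phi^\tau_p(q)\notin\R\,R_p(q).
\end{equation}
This set is the projection of a locally closed subset of $\mathcal P\times\Omega\times(0,\infty)$, so it is $\sigma$-compact and hence measurable. Fix $q$ and all $p_j$ with $j\neq i$. The map $(p_i,\tau)\mapsto\phi_p^\tau(q)$ is an immersion at each solution of (\ref{moved}). So these solutions are isolated, and there are only countably many. By Fubini's theorem, $E_i$ is a null set.

We claim that $(p,q)\in\bigcup_iE_i$ whenever $q\in\Omega$ is periodic for $\phi_p$. Let $\tau$ be the minimal period of $q$. The variational equation gives $\partial_{p_i}\phi_p^\tau(q)=\epsilon_iD(k_i)$, where
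$$D(k)=\int_0^\tau d\phi_p^{\tau-t}\big(X_k^\alpha(\phi_p^t(q))\big)\,dt\ \in\ T_qV.$$
The map $D$ is linear and $C^1$-continuous. It therefore suffices to find one $k\in C_c^\infty(\Omega)$ with $D(k)\notin\R\,R_p(q)$. Choose $t_0\in(0,\tau)$ with $\phi^{t_0}_p(q)\in\Omega$. Choose a small Darboux chart for $\alpha/h_p$, centred at this point and contained in $\Omega\setminus\{q\}$, which meets the closed orbit only in an interval of the axis $\{z=0\}$. Let $k$ be supported in the chart, with $k/h_p=b(t)\,x_1$ near the axis, where $b$ is a bump function with integral $1$. By (\ref{field}) we have $X_k^\alpha=b(t)\,\partial_{y_1}$ along the axis. In the chart the flow is the translation in $t$, so
$$D(k)=d\phi_p^{\tau-t_0}(\partial_{y_1}),\qquad\text{whereas}\qquad R_p(q)=d\phi_p^{\tau-t_0}(\partial_t).$$
These vectors are linearly independent, and the claim is proved. A second application of Fubini's theorem gives \ref{g3} for almost every $p$.
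\end{proof}

\subsection{Inserting the plugs}

\begin{lem}\label{insert}
Let $\Lambda^{-1}\alpha\leq\beta\leq\Lambda\alpha$ and $T>0$. Let $Q_1,\dots,Q_l$ be pairwise disjoint flow boxes for $\alpha$ that do not meet $P_{4\Lambda T}(\alpha)$. Let $(\alpha_s)$ be the path obtained by applying Lemma \ref{plug} in each box with the same $\delta$. If $\delta$ is small enough, then $P_T(\alpha_s)$ is disjoint from all the boxes for every $s\in[0,1]$.
\end{lem}

\begin{proof}
Let $L_i$ be the height of $Q_i$ and let $\phi^t$ be the Reeb flow of $\alpha$. Suppose that a closed orbit of $\alpha_s$ of period at most $T$ meets one of the boxes. By \ref{p3} it consists of $N\geq1$ crossings of boxes, alternating with arcs of trajectories of $\phi^t$. We index these by $j\in\Z/N\Z$. Say that the $j$-th crossing takes place in $Q_{i(j)}$ and runs from $q_j^-$ to $q_j^+$, and that the next arc takes time $t_j$. Then
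\begin{equation}\label{chain}
\phi^{t_j}(q_j^+)=q^-_{j+1},\qquad\big|\phi^{L_{i(j)}}(q_j^-)-q_j^+\big|\leq\delta,\qquad\sum_j\big(L_{i(j)}+t_j\big)\leq4\Lambda T,
\end{equation}
where the distance is measured in the coordinates of $Q_{i(j)}$. The last inequality holds because the $j$-th crossing takes time at least $L_{i(j)}/(4\Lambda)$. In particular $N\leq4\Lambda T/\min_iL_i$.

Assume that this happens for a sequence $\delta\to0$. After passing to a subsequence, $N$ and the indices $i(j)$ are constant, and all $q_j^\pm$ and $t_j$ converge. The limits satisfy (\ref{chain}) with $\delta=0$. So they lie on a closed orbit of $\phi^t$ of period at most $4\Lambda T$ that meets $Q_{i(1)}$. This contradicts the choice of the boxes.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{main}
Let $\alpha$ and $\beta$ be contact forms on a closed co-oriented contact manifold $(V,\xi)$. Let $T,\epsilon>0$, and let $K\subset V$ be a compact set containing $P_T(\alpha)$. Then there is a $C^\infty$-continuous path of contact forms $(\alpha_s)_{s\in[0,1]}$ with $\alpha_0=\alpha$ such that the following hold.
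\begin{enumerate}[label=(m\arabic*)]
\item\label{m1} Each $\alpha_s$ lies between $\alpha$ and $\beta$.
\item\label{m2} $\alpha_s=\alpha$ on a neighbourhood of $K$ that does not depend on $s$.
\item\label{m3} The closed Reeb orbits of $\alpha_s$ of period at most $T$ are exactly those of $\alpha$.
\item\label{m4} The set of points of $V\setminus K$ at which $\alpha_1\neq\beta$ has $\alpha$-volume less than $\epsilon$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix $\Lambda$ with $\Lambda^{-1}\alpha\leq\beta\leq\Lambda\alpha$. The quotient of any two forms between $\alpha$ and $\beta$ takes values in $[\Lambda^{-1},\Lambda]$, so their volume densities differ at most by the factor $\Lambda^{n+1}$. Call a path starting at $\alpha$ \emph{admissible} if it satisfies \ref{m1}--\ref{m3}. For the endpoint $\gamma$ of an admissible path, consider the open set
$$U(\gamma)=\{q\in V\setminus K:\ \gamma_q\neq\beta_q\}.$$
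We claim that the path can be prolonged to an admissible path whose endpoint $\gamma''$ satisfies
\begin{equation}\label{step}
\vol_\alpha U(\gamma'')\leq(1-\kappa')\vol_\alpha U(\gamma),\qquad\kappa'=\frac{\kappa(n,\Lambda)}{2\Lambda^{2n+2}}.
\end{equation}
Starting with the constant path and applying this finitely many times proves the theorem.

We may assume that $U(\gamma)$ is not empty. Choose an open set $\Omega$ with $\overline\Omega\subset U(\gamma)$ and $\vol_\alpha\Omega>\frac12\vol_\alpha U(\gamma)$. Since $P_T(\gamma)=P_T(\alpha)\subset K$, we can apply Lemma \ref{generic} to $\gamma$, $\beta$ and $\Omega$. We obtain a path from $\gamma$ to a form $\gamma'$. Along this path the form changes only in $\overline\Omega$, and no closed orbit of period at most $T$ meets $\overline\Omega$. So these orbits do not change, and the prolonged path is admissible.

By Lemma \ref{stable} and \ref{g3}, the set $\Omega\setminus P_{4\Lambda T}(\gamma')$ is open and has full measure in $\Omega$. Choose in it finitely many pairwise disjoint flow boxes for $\gamma'$, of total $\alpha$-volume at least $\frac12\vol_\alpha U(\gamma)$. Applying Lemma \ref{insert} to $\gamma'$ and $\beta$, we obtain a path from $\gamma'$ to a form $\gamma''$. The form changes only in the boxes, and these meet no closed orbit of period at most $T$ at any stage. Hence the prolonged path is again admissible.

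Since $\gamma''$ lies between $\gamma$ and $\beta$, we have $U(\gamma'')\subset U(\gamma)$. By \ref{p2}, $\gamma''=\beta$ on at least the fraction $\kappa$ of the $\gamma'$-volume of the boxes, and so on at least the fraction $\kappa\Lambda^{-2n-2}$ of their $\alpha$-volume. This proves (\ref{step}).
\end{proof}

The theorem fails for $T=\infty$. Indeed, on $S^3$ a contact form with exactly two simple closed orbits has volume equal to the product of their periods \cite{CGHHL23}. So the volume of an irrational ellipsoid cannot be changed while all of its closed orbits are kept and none is created.

\section{The systolic ratio of pinched contact forms}

The first consequence is that, between two given forms, the minimal period and the volume can be optimized independently of each other.

\begin{thm}\label{pinched}
Let $\beta\leq\alpha$ be contact forms on $(V,\xi)$. For all $0<T<\Tmin(\alpha)$ and $\epsilon>0$ there is a contact form $\alpha'$ with $\beta\leq\alpha'\leq\alpha$ such that
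$$\Tmin(\alpha')>T,\qquad\vol_\alpha\{\alpha'\neq\beta\}<\epsilon,\qquad\vol(\alpha')<\vol(\beta)+\epsilon.$$
Consequently
\begin{equation}\label{supformula}
\sup_{\beta\leq\gamma\leq\alpha}\rho(\gamma)=\frac1{\vol(\beta)}\Big(\sup_{\beta\leq\gamma\leq\alpha}\Tmin(\gamma)\Big)^{n+1}.
\end{equation}
In particular (\ref{growth}) holds for every contact form $\beta$ and every $\Lambda\geq1$.
\end{thm}

\begin{proof}
Apply Theorem \ref{main} with $K=P_T(\alpha)=\emptyset$ and put $\alpha'=\alpha_1$. The first two inequalities are \ref{m3} and \ref{m4}. The third follows from the second, since $\alpha'\leq\alpha$.

In (\ref{supformula}) the left side is at most the right side, because $\vol(\gamma)\geq\vol(\beta)$. Conversely, the first part applied to the pair $\beta\leq\gamma$ shows that the left side is at least $\Tmin(\gamma)^{n+1}/\vol(\beta)$ for each $\gamma$. Taking $\gamma=\alpha=\Lambda\beta$ gives (\ref{growth}).
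\end{proof}

If $\alpha$ has a closed orbit, we may take $K$ to be this orbit, which is a null set. Then $\alpha'$ has the same closed orbit, so its systolic ratio is finite.

On the sphere we can evaluate (\ref{supformula}). Let $\alpha_{\rm st}$ be the restriction of the form $\lambda$ of $\R^{2n+2}$ to the unit sphere. Its kernel is $\xi_{\rm st}$, and $\rho(\alpha_{\rm st})=1$. The contact form $f\alpha_{\rm st}$ corresponds to the star-shaped domain $\{rz:\ z\in S^{2n+1},\ 0\leq r\leq\sqrt{f(z)}\}$, and the order of forms corresponds to the inclusion of domains. We call the form \emph{convex} if this domain is convex.

\begin{thm}\label{spheres}
Let $\beta\leq\alpha$ be contact forms on $(S^{2n+1},\xi_{\rm st})$, and assume that $\alpha$ is convex. Then
$$\sup_{\beta\leq\gamma\leq\alpha}\rho(\gamma)=\frac{\Tmin(\alpha)^{n+1}}{\vol(\beta)}.$$
In particular (\ref{growth}) is an equality for every convex $\beta$, and for every $\Lambda\geq1$,
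$$\sup\Big\{\rho(f\alpha_{\rm st}):\ \frac{\max f}{\min f}\leq\Lambda\Big\}=\Lambda^{n+1}.$$
\end{thm}

\begin{proof}
We use three properties of the first Ekeland--Hofer capacity $c$, see \cite{EH89,Vit89}. It is monotone under inclusion. On a smooth star-shaped domain it is a period, not necessarily minimal, of a closed Reeb orbit on the boundary. On a smooth convex domain it is the least such period. Hence $\gamma\leq\alpha$ implies
$$\Tmin(\gamma)\leq c(\gamma)\leq c(\alpha)=\Tmin(\alpha),$$
and the first formula follows from (\ref{supformula}). For the remaining claims take $\alpha=\Lambda\beta$ and use the scale invariance of $\rho$.
\end{proof}

The upper bound in this theorem is a standard consequence of the existence of capacities. What is new is that it is sharp for all $\beta$ and $\alpha$.

The next result keeps the short orbits instead of removing them.

\begin{thm}\label{anyvolume}
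Let $\alpha$ be a contact form on $(V,\xi)$, and let $T>0$ be such that $P_T(\alpha)$ is a null set. This holds for all $T$ if $\alpha$ is non-degenerate. Then for every $v>0$ there is a contact form $\alpha'$ with the following properties.
\begin{enumerate}[label=(v\arabic*)]
\item\label{v1} $\vol(\alpha')=v$. Moreover $\alpha'\leq\alpha$ if $v\leq\vol(\alpha)$, and $\alpha'\geq\alpha$ otherwise.
\item\label{v2} The forms $\alpha'$ and $\alpha$ have the same closed orbits of period at most $T$, and they coincide near these orbits.
\item\label{v3} Assume that $\alpha$ is non-degenerate. Let $c$ be a continuous real function on the space of contact forms whose value at each form is a finite sum of periods of that form. If $c(\alpha)<T$, then $c(\alpha')=c(\alpha)$.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $v\neq\vol(\alpha)$. Choose a constant multiple $\beta$ of $\alpha$ such that $v$ lies strictly between $\vol(\alpha)$ and $\vol(\beta)$, and apply Theorem \ref{main} with $K=P_T(\alpha)$. By \ref{m1} and \ref{m4}, $\vol(\alpha_1)$ tends to $\vol(\beta)$ as $\epsilon\to0$. So for small $\epsilon$ some form $\alpha'=\alpha_s$ on the path has volume $v$, and it satisfies \ref{v1} and \ref{v2}.

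A non-degenerate form has finitely many closed orbits of period at most $T$. By \ref{m3}, the continuous function $s\mapsto c(\alpha_s)$ therefore takes only finitely many values below $T$. Since it starts below $T$, it is constant.
\end{proof}

For instance, \ref{v3} applies to the ECH capacities of star-shaped domains in $\R^4$, which are continuous and are sums of periods, see \cite{Iri15}. The asymptotics of these capacities determine the volume \cite{CGHR15}. By contrast, every non-degenerate star-shaped domain can be deformed to one of any prescribed volume without changing any given finite number of them.

We can also apply Theorem \ref{anyvolume} to an irrational ellipsoid. For any $N$ we get forms on $(S^{2n+1},\xi_{\rm st})$ of arbitrarily large systolic ratio whose closed orbits of period at most $N\Tmin$ are those of the ellipsoid, with the same Conley--Zehnder indices. So these forms are dynamically convex up to that period.

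\section{Rotation numbers on the three-sphere}

This section is independent of the previous ones and concerns closed orbits of all periods. Let $\alpha$ be a contact form on $S^3$. The plane bundle $TS^3/\R R_\alpha\cong\ker\alpha$ has an oriented trivialization, which is unique up to homotopy. The \emph{mean rotation number} $\rot(\gamma)$ of a closed orbit $\gamma$ is the asymptotic number of full turns per unit time that the linearized flow along $\gamma$ makes in this trivialization. It is half the mean Conley--Zehnder index per unit time. Following \cite{ABHS18b}, we put
$$s(\alpha)=\Tmin(\alpha)\inf_\gamma\rot(\gamma),\qquad S(\alpha)=\Tmin(\alpha)\sup_\gamma\rot(\gamma).$$
For the standard form, $s=S=2$. Question (iii) in \cite[Section 1.2]{ABHS18b} asks whether, for a tight form and $N\in\N$, the inequality $\rho(\alpha)\geq N$ implies
\begin{equation}\label{question}
s(\alpha)\leq2-(N-1)^2\qquad\text{and}\qquad S(\alpha)-s(\alpha)\geq(N-1)^2.
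\end{equation}
The examples of that paper use one rotation of order $N$, followed by one negative twist. We use their construction for $N=2$, but apply it repeatedly inside its own periodic region.

For $z\in\mathbb C$ write $a=\pi|z|^2$, and let $\vartheta\in\R/\Z$ be the angle, so that $\lambda=a\,d\vartheta$. A \emph{tube of type $(A,T,m)$} for $\alpha$ is an embedded open solid torus $\R/\Z\times\{a<A\}$, with coordinates $(\varphi,z)$, on which $\alpha=T\,d\varphi+\lambda$ and whose orbits have mean rotation number $m/T$. The linearized flow preserves the coordinate frame of the discs $\{\varphi={\rm const}\}$. Thus $m$ is the number of turns that this frame makes in the global trivialization along a circle $\R/\Z\times\{z\}$.

\begin{lem}\label{twist}
Consider a tube of type $(A,T,m)$ for $\alpha$. Let $w_0\in\R$ satisfy $T':=T+w_0A>0$, and let $0<\eta<A/2$. Then $\alpha$ is isotopic, through contact forms that agree with $\alpha$ outside a compact subset of the tube, to a form $\alpha'$ with the following properties.
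\begin{enumerate}[label=(t\arabic*)]
\item\label{t1} The tube is invariant under the Reeb flow of $\alpha'$. The closed orbits outside it keep their periods and mean rotation numbers.
\item\label{t2} For each closed orbit in the tube there are $w$ between $0$ and $w_0$ and $\bar a\in[A-\eta,A]$ such that its period is a multiple of $T+\bar aw$ and its mean rotation number is $(m+w)/(T+\bar aw)$.
\item\label{t3} The $\alpha'$-volume of the tube is $AT'+O(\eta)$.
\item\label{t4} If $w_0\in\frac12+\Z$, then the tube contains a tube for $\alpha'$ of type $$\big(A/2-\eta,\ 2T'+O(\eta),\ 2m+2w_0\big).$$
\end{enumerate}
The implied constants depend only on upper bounds for $A$ and $|w_0|$. The kernel of the form may change along the isotopy.
\end{lem}

\begin{proof}
Let $w:[0,A]\to\R$ be a smooth monotone function that equals $w_0$ on $[0,A-\eta]$ and vanishes near $A$. On the tube put
$$\alpha'=b(a)\,d\varphi+\lambda,\qquad b(a)=T+\int_a^Aw,\qquad\tau(a)=b(a)+a\,w(a).$$
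We have $\tau'=aw'$ and $\tau(A)=T$. Since $w'$ has one sign and is supported in $[A-\eta,A]$, it follows that $\tau(a)=T+\bar a\,w(a)$ for some $\bar a\in[A-\eta,A]$ depending on $a$. In particular $\tau\geq\min(T,T')>0$. A direct computation gives
$$\alpha'\wedge d\alpha'=\tau\,d\varphi\wedge da\wedge d\vartheta,\qquad R_{\alpha'}=\frac{\partial_\varphi+w(a)\,\partial_\vartheta}{\tau(a)}.$$
So $\alpha'$ is a contact form, and \ref{t3} holds. Multiplying $w$ by a parameter in $[0,1]$ gives the isotopy.

The global trivialization can be chosen continuously along the isotopy, and the Reeb vector fields stay transverse to the discs. This gives \ref{t1}. It also shows that the frame of the discs still makes $m$ turns along the $\varphi$-circles, and it makes none along the meridians. One revolution in $\varphi$ takes time $\tau(a)$ and acts on the disc by $z\mapsto e^{2\pi iw(a)}z$. In the frame of the discs, the linearized flow during one revolution is a rotation by $w(a)$ turns composed with a shear along the circle. This proves \ref{t2}.

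Now let $w_0\in\frac12+\Z$. On $\{a<A-\eta\}$ the function $\tau$ is a constant $\tau_0=T'+O(\eta)$, and the return map is $z\mapsto-z$. So the orbits through an open half of the disc $\{\varphi=0,\ a<A-\eta\}$ have minimal period $2\tau_0$, and each of them meets this half-disc once. The half-disc has area $(A-\eta)/2$, so it contains an area-preserving copy of the disc $\{a<A/2-\eta\}$. Moving this copy by the Reeb flow, we get an embedded solid torus on which $\alpha'=2\tau_0\,d\varphi+\lambda'$ with $d\lambda'=d\lambda$. Write $\lambda'=\lambda+du$ and replace $\varphi$ by $\varphi+u/(2\tau_0)$. This gives a tube. Its orbits have mean rotation number $(m+w_0)/\tau_0$, which proves \ref{t4}.
\end{proof}

\begin{thm}\label{rotation}
For every integer $k\geq2$ and every $\epsilon>0$ there is a contact form $\alpha$ on $(S^3,\xi_{\rm st})$ with
$$|\rho(\alpha)-2^k|<\epsilon,\qquad s(\alpha)>1-(k-1)2^k-\epsilon,\qquad S(\alpha)\leq2.$$
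In particular, for every $N\geq2$ there is such a form with $\rho(\alpha)\geq N$, $s(\alpha)>-2N\log_2N$ and $S(\alpha)\leq 2$. Both inequalities in (\ref{question}) fail for $N=7$ and for all large $N$.
\end{thm}

\begin{proof}
We start with $\alpha_{\rm st}/\pi$, whose orbits have period $1$ and mean rotation number $2$. The map $(\varphi,z)\mapsto e^{2\pi i\varphi}\big(z,\sqrt{1-|z|^2}\big)$ shows, after rescaling $z$, that the complement of one Hopf circle is a tube $W_0$ of type $(1,1,2)$. We apply Lemma \ref{twist} successively to tubes $W_0\supset W_1\supset\dots\supset W_k$, where $W_{j+1}$ is the tube that \ref{t4} provides inside $W_j$. We always use the same small $\eta$, and in $W_j$ we use the twist
$$w_0=\tfrac12,\qquad w_j=-2^j-\tfrac32\quad(1\leq j<k),\qquad w_k=-2^k-2.$$
From now on the implied constants may depend on $k$. By induction, the type $(A_j,T_j,m_j)$ of $W_j$ for $1\leq j\leq k$ is
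$$A_j=2^{-j}+O(\eta)\leq\tfrac12,\qquad T_j=2+2^{1-j}+O(\eta),\qquad m_j=3+(2-j)2^j.$$
Indeed, the first step gives $(\frac12,3,5)$ up to $O(\eta)$, and for $1\leq j<k$ we have
$$T_j+w_jA_j=1+2^{-j-1}+O(\eta),\qquad m_j+w_j=\tfrac32-(j-1)2^j.$$
In the last step
$$T_k+w_kA_k=1+O(\eta),\qquad m_k+w_k=1-(k-1)2^k=:-M<0.$$
Let $\alpha$ be the final form. By Gray's stability theorem we may assume, after a diffeomorphism, that its kernel is $\xi_{\rm st}$.

By \ref{t3} and \ref{t4}, each set $W_j\setminus W_{j+1}$ has volume $O(\eta)$, and $W_k$ has volume $2^{-k}+O(\eta)$. The Hopf circle outside $W_0$ still has period $1$ and mean rotation number $2$. Every other closed orbit lies in a last tube $W_j$, and by \ref{t1} it is described by \ref{t2} for the twist in that tube. The formulas above give
$$T_j+\bar aw\geq1-O(\eta),\qquad m_j+w\geq-M.$$
Hence $1-O(\eta)\leq\Tmin(\alpha)\leq1$, and
$$\rho(\alpha)=2^k+O(\eta),\qquad s(\alpha)\geq-M-O(\eta).$$

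It remains to see that all mean rotation numbers are at most $2$. For $j=0$ we have $w\geq0$ and $\bar a\geq\frac12$, so $2+w\leq2(1+\bar aw)$. For $j\geq1$ we have $w\leq0$, $\bar a\leq\frac12$ and $m_j\leq2T_j$, so $m_j+w\leq2(T_j+\bar aw)$. Taking $\eta$ small proves the first statement.

Given $N\geq2$, choose $k$ with $2^{k-1}\leq N<2^k$ and take $\epsilon<1$. Then $\rho(\alpha)>N$ and $s(\alpha)>-(k-1)2^k\geq-2N\log_2N$. For $N=7$ this gives $s(\alpha)>-16$ and $S(\alpha)-s(\alpha)<18$, whereas (\ref{question}) requires $s(\alpha)\leq-34$ and $S(\alpha)-s(\alpha)\geq36$.
\end{proof}

We do not know whether $s(\alpha)$ must tend to $-\infty$ when $\rho(\alpha)$ tends to $\infty$, which is Question (ii) of \cite{ABHS18b}. A positive answer would bound the systolic ratio of dynamically convex forms on $S^3$.

\begin{thebibliography}{CGHHL23}

\bibitem[AB23]{AB23} A. Abbondandolo and G. Benedetti, \emph{On the local systolic optimality of Zoll contact forms}, Geom. Funct. Anal. 33 (2023), 299--363.

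\bibitem[ABE23]{ABE23} A. Abbondandolo, G. Benedetti and O. Edtmair, \emph{Symplectic capacities of domains close to the ball and Banach--Mazur geodesics in the space of contact forms}, arXiv:2312.07363.

\bibitem[ABHS18a]{ABHS18a} A. Abbondandolo, B. Bramham, U. L. Hryniewicz and P. A. S. Salom\~ao, \emph{Sharp systolic inequalities for Reeb flows on the three-sphere}, Invent. Math. 211 (2018), 687--778.

\bibitem[ABHS18b]{ABHS18b} A. Abbondandolo, B. Bramham, U. L. Hryniewicz and P. A. S. Salom\~ao, \emph{Systolic ratio, index of closed orbits and convexity for tight contact forms on the three-sphere}, Compos. Math. 154 (2018), 2643--2680.

\bibitem[ABHS19]{ABHS19} A. Abbondandolo, B. Bramham, U. L. Hryniewicz and P. A. S. Salom\~ao, \emph{Contact forms with large systolic ratio in dimension three}, arXiv:1709.01621.

\bibitem[Alb91]{Alb91} G. Alberti, \emph{A Lusin type theorem for gradients}, J. Funct. Anal. 100 (1991), 110--118.

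\bibitem[APB14]{APB14} J. C. \'Alvarez Paiva and F. Balacheff, \emph{Contact geometry and isosystolic inequalities}, Geom. Funct. Anal. 24 (2014), 648--669.

\bibitem[AMO08]{AMO08} S. Artstein-Avidan, V. Milman and Y. Ostrover, \emph{The M-ellipsoid, symplectic capacities and volume}, Comment. Math. Helv. 83 (2008), 359--369.

\bibitem[CGHHL23]{CGHHL23} D. Cristofaro-Gardiner, U. Hryniewicz, M. Hutchings and H. Liu, \emph{Contact three-manifolds with exactly two simple Reeb orbits}, Geom. Topol. 27 (2023), 3801--3831.

\bibitem[CGHR15]{CGHR15} D. Cristofaro-Gardiner, M. Hutchings and V. G. B. Ramos, \emph{The asymptotics of ECH capacities}, Invent. Math. 199 (2015), 187--214.

\bibitem[CGM20]{CGM20} D. Cristofaro-Gardiner and M. Mazzucchelli, \emph{The action spectrum characterizes closed contact 3-manifolds all of whose Reeb orbits are closed}, arXiv:1901.10617.

\bibitem[Cro88]{Cro88} C. B. Croke, \emph{Area and the length of the shortest closed geodesic}, J. Differential Geom. 27 (1988), 1--21.

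\bibitem[EH89]{EH89} I. Ekeland and H. Hofer, \emph{Symplectic topology and Hamiltonian dynamics}, Math. Z. 200 (1989), 355--378.

\bibitem[Gei08]{Gei08} H. Geiges, \emph{An introduction to contact topology}, Cambridge University Press, 2008.

\bibitem[GHS26]{GHS26} H. Geiges, J. Hedicke and M. Sa\u glam, \emph{Bott-integrable contact forms with large systolic ratio}, arXiv:2604.19237.

\bibitem[Gro83]{Gro83} M. Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. 18 (1983), 1--147.

\bibitem[Her98]{Her98} D. Hermann, \emph{Non-equivalence of symplectic capacities for open sets with restricted contact type boundary}, Pr\'epublication d'Orsay 32, 1998.

\bibitem[HLOQS26]{HLOQS26} X. Hu, L. Liu, Y. Ou, Z. Qiao and P. A. S. Salom\~ao, \emph{ECH constraints and twist dynamics in the spatial isosceles three-body problem}, arXiv:2602.24025.

\bibitem[Iri15]{Iri15} K. Irie, \emph{Dense existence of periodic Reeb orbits and ECH spectral invariants}, J. Mod. Dyn. 9 (2015), 357--363.

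\bibitem[Sa\u g18]{Sag18} M. Sa\u glam, \emph{Contact forms with large systolic ratio in arbitrary dimensions}, arXiv:1806.01967.

\bibitem[Sa\u g20]{Sag20} M. Sa\u glam, \emph{Reeb flows with small contact volume and large return time to a global section}, arXiv:2003.04729.

\bibitem[Vit89]{Vit89} C. Viterbo, \emph{Capacit\'es symplectiques et applications}, Ast\'erisque 177--178 (1989), 345--362.

\end{thebibliography}
\end{document}
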